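\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\bW}{\mathbf W}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\legs}{legs}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[The $\phi^4$ beta function at large order]{The minimally subtracted $\phi^4$ beta function at large order and the primitive dominance conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture dating from the early instanton calculations says that the minimally subtracted beta function of four-dimensional $\phi^4$ theory is given, at large order, by its primitive graphs alone. We settle this conjecture for the full $O(N)$-symmetric theory, for every real $N>0$. The ratio of the $k$th coefficient to its primitive part tends to $e^{-(N+8)/18}$. The primitive graphs therefore have the right order of magnitude, but the conjecture is false.

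The proof expands the Dyson-Schwinger equations at the Wilson-Fisher fixed point, where no renormalons occur. The graphs that survive at large order are primitive graphs with finitely many one-loop insertions, and we compute their effect from a random electrical network on the $4$-regular tree.
\end{abstract}
\maketitle

\section{Introduction}

The solution of a Dyson-Schwinger equation is assembled from the Feynman integrals of the primitive graphs, those with no subdivergence. Courtiel and Yeats \cite{CY} worked out this assembly for the next-to${}^k$ leading log expansions, and found that only the primitives with one or two loops matter asymptotically. They left open what governs the large orders once the truncation is removed. It could be the primitives of high loop order, or it could be small graphs inserted into each other many times, which produce renormalons. They point to a conjecture, reviewed in \cite[Section 4]{Mc}, that the primitives dominate. Its precise form concerns the following numbers.

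\begin{defi}
Consider $N$ scalar fields in dimension $4-2\eps$ with interaction $16\pi^2g\,(\phi^2)^2/4!$, renormalized by minimal subtraction (MS) as in \cite{KP}. Write
\[
\mu\frac{dg}{d\mu}=-2\eps g+\sum_{k\ge2}\beta_k(-g)^k,
\]
and let $\beta_k^{\rm prim}$ be the contribution of the primitive four-point graphs to $\beta_k$. Both are polynomials in $N$.
\end{defi}

The conjecture is that $\beta_k/\beta_k^{\rm prim}\to1$. It goes back to \cite{BLZ,MWB}, and numerical studies \cite{KP,Ba,BT,BF,Bo25} have not decided it. Our main result does.

\begin{theo}\label{main}
For every real $N>0$,
\[
\lim_{k\to\infty}\frac{\beta_k}{\beta_k^{\rm prim}}=e^{-(N+8)/18}
\qquad\text{and}\qquad
\lim_{k\to\infty}\frac{\beta_{k+1}}{k\,\beta_k}=1 .
\]
\end{theo}

No class of graphs is left out of $\beta_k$. The theorem thus determines the net effect of all nested and overlapping subdivergences, including propagator corrections, up to a factor $1+o(1)$. For $N=1$ the primitives overshoot by a factor $\sqrt e$. The proof also gives the growth predicted in \cite{BLZ} for an $\eps$-expansion.

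\begin{cor}\label{omega}
The coefficients $\omega_k$ of the correction-to-scaling exponent $\sum\omega_k\eps^k$ in dimension $4-2\eps$ satisfy $\omega_{k+1}/\omega_k\sim-6k/(N+8)$.
\end{cor}

The closest rigorous results are the upper bounds of \cite{CR,MNRS,DFR}, which are accurate at best up to a factor $e^{o(k)}$ and do not concern the MS scheme. Section~\ref{compare} compares our work with these and with the numerical evidence.

The individual MS counterterms are hard to estimate, and we never use them. The beta function is determined by the correction-to-scaling exponent, which does not depend on the scheme. In Section~\ref{fixed} we compute that exponent from an expansion in which each graph with $k$ vertices contributes at most $C^k$. Section~\ref{shape} describes a typical large primitive graph together with its Schwinger parameters. Section~\ref{dominance} finds the insertions that matter, and Section~\ref{final} returns to the MS scheme.

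Throughout, $C$ and $c$ denote positive constants which may depend on $N$ and change from line to line.

\section{Background}

\subsection{Graphs and forests}

Our graphs are labelled. The vertices are $1,\dots,k$, and each has four numbered half-edges. Some half-edges are numbered external legs, and the others are matched into edges. A vertex with an external leg is a \emph{terminal}. Joining half-edge $1$ to $2$ and $3$ to $4$ at every vertex decomposes a graph $G$ into strands. If $s(G)$ strands are closed, the \emph{weight} of $G$ is
\[
w(G)=N^{s(G)}/(k!\,24^k).
\]
These weights give the usual symmetry and $O(N)$ factors. For two or four legs their sum is at most $C^kk!$.

A \emph{subgraph} is a nonempty set of edges with their endpoints. Its \emph{legs} are the remaining half-edges at these endpoints.

\begin{defi}
Let $G$ be connected, with $k\ge2$ vertices. It is a \emph{skeleton} if all its proper subgraphs have at least four legs. We speak of a \emph{vertex} or \emph{propagator} skeleton when there are four or two external legs. A subgraph is \emph{divergent} if it has four legs and misses some vertex. A vertex skeleton with no divergent subgraph is \emph{primitive}.

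A \emph{forest} $F$ is a set of divergent subgraphs, any two of which are nested or vertex-disjoint. Its \emph{pieces} are obtained from each $\gamma\in F\cup\{G\}$ by contracting the members of $F$ properly contained in $\gamma$.
\end{defi}

Every proper subgraph of a primitive graph has at least six legs. The pieces of a maximal forest of a vertex skeleton are primitive. We use the standard insertion rule: a sum over skeletons with a marked forest is a sum over the pieces and the vertices where they are inserted. The weights multiply, provided we average over the eight gluings that respect the strands.

\begin{ex}
The vertex skeletons with two vertices are the double edges, or \emph{bubbles}. Their total weight is $b_2=(N+8)/6$.
\end{ex}

\subsection{Feynman integrands as electrical networks}

Give each edge a resistance $\alpha_e=e^{t_e}$, and let $\alpha_v=e^{t_v}$ be the least resistance at the vertex $v$. Let $U_G=\sum_T\prod_{e\notin T}\alpha_e$, summed over spanning trees. This is the determinant of the energy $\sum\alpha_ef_e^2$ on the lattice of cycles $f$. We use the energy as inner product on the cycle space. If $G$ comes from $\Gamma$ by inserting graphs $\gamma_v$, a Schur complement gives
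\begin{equation}\label{schur}
U_G=U_\Gamma\prod_vU_{\gamma_v}\cdot\det\Big(1+\sum_vr_v\Big).
\end{equation}
Here $r_v$ is the quadratic form on the cycles $f$ of $\Gamma$ giving the least energy of a current in $\gamma_v$ that agrees with $f$ on its legs.

For a forest $F$, let $U_F$ be the product of $U$ over the pieces. It consists of the monomials of $U_G$ whose tree is connected on each member of $F$, so it decreases as $F$ grows. For a vertex skeleton put
\[
I_G=U_G^{-2}\prod_e\alpha_e,\qquad I_F=U_F^{-2}\prod_e\alpha_e .
\]
These are invariant under a common shift of the $t_e$. For vertex skeletons, $dt$ denotes Lebesgue measure modulo this shift, normalized by fixing one coordinate. The period of a primitive graph is $\cP(\Gamma)=\int I_\Gamma\,dt$, and \cite{KP,BF}
\[
p_k:=\tfrac12\beta_k^{\rm prim}=\sum_{\Gamma\text{ primitive, }k\text{ vertices}}w(\Gamma)\cP(\Gamma).
\]

A non-terminal vertex $v$ can be \emph{split} in two along a nonempty proper subset $A$ of its half-edges. Let $\ell_{v,A}(f)$ be the current leaving $v$ through $A$. Then $R_{v,A}=\|\ell_{v,A}\|^{-2}$ is the effective resistance between the two halves. For any choice of one splitting per vertex, Cauchy-Schwarz gives $\sum_v\alpha_v\ell_v(f)^2\le8\sum_e\alpha_ef_e^2$. Hence
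\begin{equation}\label{gram}
\text{the Gram matrix $Q$ of the vectors }(\alpha_v/8)^{1/2}\ell_v\text{ satisfies }0\le Q\le1 .
\end{equation}

\subsection{Power counting}

Let $\osc_v(t)$ be the difference between the largest and smallest $t_e$ at $v$, and let $\Omega(t)=\sum_v\osc_v(t)$. A \emph{cluster at level $\tau$} is a component of the subgraph $\{e:t_e\le\tau\}$. The divergent clusters, at all levels, form a forest $\cH=\cH(t)$. For $\gamma\in\cH$, let $\gap(\gamma)$ be the length of the interval of levels at which $\gamma$ is a cluster.

\begin{lem}\label{power}
Let $G$ be a vertex skeleton.

(a) If $F\subset\cH$ then, summing over the clusters at level $\tau$,
\[
I_F\le I^{\rm tr}:=\exp\Big(-\int_{-\infty}^{\max t}\sum_\gamma\frac{\legs(\gamma)-4}2\,d\tau\Big)\le e^{-\Omega/6}\prod_{\gamma\in\cH}e^{\gap(\gamma)} .
\]

(b) Suppose that splitting the vertices of a set $B$, possibly empty, gives a connected graph $G^B$. Choose an edge $e(v)$ at each $v\in B$. Every spanning tree $T$ of $G^B$ satisfies
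\[
\Big|\sum_{e\notin T}t_e+\sum_{v\in B}t_{e(v)}-\frac12\sum_et_e\Big|\le3\Omega(t).
\]
So $\Lambda_B(t)=\log U_{G^B}+\sum_Bt_{e(v)}-\frac12\sum t_e$ satisfies $|\Lambda_B(t)-\Lambda_B(t')|\le3\Omega(t-t')$.
\end{lem}

\begin{proof}
(a) The minimal spanning tree is connected on every cluster, so its monomial occurs in $U_F$. Keeping only this monomial gives $I^{\rm tr}$. Next, $\Omega$ is at most the integral of the total number of legs of the clusters. Finally $(l-4)/2\ge l/6$ for $l\ge6$.

(b) The linear form vanishes on constants, so it suffices to treat the indicator of a proper subgraph $X$. Let $d\ge1$ be the number of vertices meeting both $X$ and its complement. Counting half-edges gives $|V(X)|\le|X|/2+2d$. Also $|T\cap X|\le|V(X)|+|B\cap V(X)|$. So the form is at least $-3d$. Passing to the complement gives the upper bound.
\end{proof}

As coordinates we often take differences $t_e-t_{e'}$ of adjacent edges, along a spanning tree of the adjacency relation. Their absolute values sum to at most $3\Omega$, so $\int e^{-c\Omega}dt\le C^k$. For primitive $\Gamma$ the lemma gives $C^{-k}e^{-6\Omega}\le I_\Gamma\le e^{-\Omega/6}$. With H\"older's inequality we obtain, for $0\le\theta\le3/4$,
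\begin{equation}\label{holder}
C^{-k}\le\cP(\Gamma)\le C^k,\qquad \int I_\Gamma^{1-\theta}dt\le C^{\theta k}\cP(\Gamma).
\end{equation}

\subsection{Results used from the literature}\label{quoted}

\emph{Renormalization} \cite{BM}. After multiplication by a factor independent of the momentum, the massless propagator is a power series in the MS coupling with coefficients holomorphic at $\eps=0$.

\emph{The sharp Hardy-Littlewood-Sobolev inequality} \cite{Li}. On $\R^4$ put
\[
K(\xi,\xi')=\sqrt{2/3}\;\pi^{-1}|\xi-\xi'|^{-2},\qquad\psi(\xi)=(1+|\xi|^2)^{-1}.
\]
Then $\langle f,Kf\rangle\le\|f\|_{4/3}^2$, with equality for $f=\psi^3$. If $f\ge0$, $\|f\|_{4/3}=1$ and $\langle f,Kf\rangle\to1$, the $L^{4/3}$ distance from $f$ to the normalized translates and dilates of $\psi^3$ tends to $0$ \cite{Ca}.

\emph{Spanning trees} \cite{McK,Ly}. If connected graphs of bounded degree with $n$ vertices converge locally to the $4$-regular tree, they have $(27/8)^ne^{o(n)}$ spanning trees.

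\emph{Random graphs}. A uniformly random graph with four legs is primitive with probability bounded away from $0$ as $n\to\infty$ \cite{Bo17}. A function of a uniform matching that changes by $O(1)$ under a switching of two edges deviates from its mean by $\lambda$ with probability at most $2e^{-c\lambda^2/n}$ \cite{Wo}.

\section{An expansion at the fixed point}\label{fixed}

We subtract a divergent subgraph only when it is a cluster, and compensate with a running coupling at each vertex. This is the effective expansion of Gallavotti and Nicol\`o \cite{GN}. The idea of reading exponents from skeleton equations at the fixed point goes back at least to \cite{TA}.

\subsection{Subtracted integrands}

Let $F$ be a forest of a skeleton. For a vertex skeleton put $\varphi_F=U_F^{-2+\eps}$. For a propagator skeleton with momentum $q$ put
\[
\varphi_F=U_F^{-2+\eps}\,h(q^2R_F)/q^2,\qquad h(s)=1-(1+s)e^{-s},
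\]
where $R_F$ is the effective resistance between the two terminals of the outermost piece. In both cases let
\[
J=\sum_{F\subset\cH}(-1)^{|F|}\varphi_F .
\]
For $\gamma\in\cH$, let $\alpha^{\rm out}_\gamma$ be the least resistance of an edge containing a leg of $\gamma$. Put $\alpha(\gamma)=\sum_{e\in\gamma}\alpha_e$ and $\rho_\gamma=\alpha(\gamma)/\alpha^{\rm out}_\gamma$.

\begin{lem}\label{subtract}
There is $C_0\ge1$ such that, for $|\eps|\le1$ and every vertex skeleton,
\[
|J|\le\prod_{\gamma\in\cH}C_0\min(1,\rho_\gamma)\cdot\max_{F\subset\cH}|U_F^{-2+\eps}| .
\]
For a propagator skeleton with $q^2=1$, the same holds with a factor $\min(1,R_F^2)$ inside the maximum.
\end{lem}

\begin{proof}
Fix a small $c_0$, and let $\cH'$ consist of the $\gamma\in\cH$ with $\rho_\gamma\le c_0$. We estimate separately each choice of $F\setminus\cH'$. Such a choice cuts the graph into pieces, in which the ratios $\rho_\gamma$ can only decrease. It is therefore enough to treat the alternating sum over $F\subset\cH'$.

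For $\gamma\in\cH'$ take a complex $y_\gamma$ with $|y_\gamma|\le2c_0/\rho_\gamma$. Multiply $\alpha_e$ by $\prod_{\gamma\ni e}y_\gamma$, and divide $U_G$ by each $y_\gamma$ to the power of the loop number of $\gamma$. The resulting polynomial $U(y)$ takes the values $U_F$ on $\{0,1\}^{\cH'}$. Identity \eqref{schur} persists, with least energy read as stationary value.

Let $r_\gamma$ be the energy form of $\gamma$ on its leg currents $j$, including the factors $y$ of smaller clusters only. We claim by induction that $\|r_\gamma\|\le30\alpha(\gamma)$. Contract the maximal members $\gamma'$ of $\cH'$ inside $\gamma$. The energy becomes $\sum\alpha_ef_e^2+\sum y_{\gamma'}r_{\gamma'}$, where $\|y_{\gamma'}r_{\gamma'}\|\le60c_0\alpha^{\rm out}_{\gamma'}$. Each edge contains at most two legs, and $\alpha^{\rm out}_{\gamma'}\le\alpha(\gamma)$. So the second sum has norm at most $120c_0\le1/2$ relative to
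\[
\|f\|_*^2=\sum\alpha_e|f_e|^2+\alpha(\gamma)|j|^2 .
\]
On cycles $\|f\|_*^2$ is the unperturbed energy. Routing $j$ along a spanning tree gives $\|f\|_*^2\le5\alpha(\gamma)|j|^2$. The Schur complement therefore has norm at most $(\frac32+2\cdot\frac94)\,5\alpha(\gamma)$, as claimed.

Each determinant in \eqref{schur} is thus that of a perturbation of the identity of norm at most $1/2$. The ranks of these perturbations add up to at most $3|\cH'|$. Hence $|\log(U(y)/U_{\cH'})|\le3|\cH'|$.

In a propagator skeleton a divergent subgraph has at most one external leg, whose current is minus the sum of the other three. The perturbation is then $O(c_0)$ relative to the energy itself. So $R(y)=R_{\cH'}(1+O(c_0))$ and $|h(R(y))|\le C\min(1,R_{\cH'}^2)$.

By Cauchy's estimate, each difference between $y_\gamma=1$ and $y_\gamma=0$ gains a factor $\rho_\gamma/c_0$.
\end{proof}

\begin{defi}
For a vertex skeleton put $W_G=I_{\cH}\prod_{\gamma\in\cH}2C_0\min(1,\rho_\gamma)$. Let $\bW_k$ be the measure $w(G)W_G\,dt$ on pairs $(G,t)$, where $G$ has $k$ vertices. For any skeleton put
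\[
\tilde J=J\prod_e\alpha_e^{1+\zeta}\prod_v\alpha_v^{-\eps-2\zeta}.
\]
We evaluate $\tilde J$ at $\max t=0$ for vertex skeletons and at $q^2=1$ for propagator skeletons.
\end{defi}

\begin{lem}\label{major}
We have
\begin{equation}\label{crude}
W_G\le C^ke^{-\Omega/6}.
\end{equation}
Let $|\eps|,|\zeta|\le\theta\le c$. Then $\sum w\int|\tilde J|e^{\theta\max|t_e|}dt$, summed over vertex skeletons with $k$ vertices, is at most $\int e^{C\theta(k+\Omega)}d\bW_k$. Summed over propagator skeletons, it is at most $C\int\diam(G)\,e^{C\theta(k+\Omega)}d\bW_k$.
\end{lem}

\begin{proof}
Let $\gamma'$ run over the children of $\gamma$ in $\cH$. Let $d_\gamma$ be their number plus the number of edges of the piece of $\gamma$. Then $\rho_\gamma\le e^{-\gap(\gamma)}d_\gamma\prod\max(1,\rho_{\gamma'})$. Multiplying over $\gamma$ gives $\prod\min(1,\rho_\gamma)\le C^k\prod e^{-\gap(\gamma)}$, and Lemma~\ref{power}(a) gives \eqref{crude}.

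When $\max t=0$, Lemma~\ref{power}(b) shows that $\log U_F$, $\sum t_v$ and $\frac12\sum t_e$ differ by $O(k+\Omega)$. Also $\max|t_e|\le\Omega$. This proves the bound for vertex skeletons.

In a propagator skeleton, cut the edge $e_0$ of largest resistance. This gives a vertex skeleton $G$ with the same $\cH$, $\rho_\gamma$ and $\alpha_v$, and with comparable weight. Each $U_F$ is divided by a factor between $\alpha_{e_0}$ and $2k\alpha_{e_0}$. Put $s=t_{e_0}-\max_Gt\ge0$. Then
\[
\alpha_{e_0}^{-1}\min(1,R_F^2)=(R_F/\alpha_{e_0})\,e^{-|\log R_F|}\le\diam(G)\,e^{-s-|\log R_F|}.
\]
The factors depending on $\eps$, $\zeta$ and $\theta$ are at most $\exp C\theta(k+\Omega+s+|\log R_F|)$. Bound the maximum over $F$ by the sum, and integrate over $s$ and the common shift of $t$.
\end{proof}

\subsection{The running coupling}

Put $x=-g$, $a=1/(4\pi\mu^2)$ and $\nabla=a\,d/da$. Let $x_0$ be $-(4\pi)^\eps$ times the bare coupling. Then
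\begin{equation}\label{ms}
\nabla x=\eps x+b(x),\qquad b(x)=\tfrac12\sum\beta_kx^k,\qquad x=x_0a^\eps+\frac{b_2}{\eps}(x_0a^\eps)^2+\cdots .
\end{equation}
Every series in $x_0a^\eps$ is a series in $x$. Call it \emph{regular} if, as a series in $x$, its coefficients extend holomorphically to $\eps=0$.

Let $f(a)/q^2$ be the full bare massless propagator at $q^2=1/a$. By the renormalization theorem, $\nabla f/f$ is regular. Put $\Pi(s)=\int_0^\infty e^{-y}y^sdy$ and $z=\Pi(\nabla)^{-1}f=1+O(x^2)$, so that the propagator equals $\int_0^\infty e^{-\alpha q^2}z(\alpha)d\alpha$. Modulo $x^{k+1}$, the operator $\nabla+\nabla f/f$ is a triangular matrix with holomorphic entries and diagonal $0,\eps,\dots,k\eps$. Hence $z/f=\Pi(\nabla+\nabla f/f)^{-1}1$ is regular, and so is $\nabla z/z$.

Define, order by order for small $\eps>0$ and summing over vertex skeletons,
\[
\lambda(a)=x_0+\sum_Gw(G)\,x_0^{k}\int_{\max\alpha\le a}U_G^{-2+\eps}\prod_ez(\alpha_e)d\alpha_e,\qquad u=a^\eps z^2\lambda .
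\]

\begin{ex}\label{oneloop}
The bubble integral with $a=1$ is $\eps^{-1}\int_0^1\max(y,1-y)^{-\eps}dy=\eps^{-1}+1-\log2+O(\eps)$. So $u=x+(b_2(1-\log2)+O(\eps))x^2+O(x^3)$.
\end{ex}

\begin{lem}\label{flow}
Summing over vertex skeletons and over propagator skeletons with $q^2=1/a$ respectively,
\begin{align}
\nabla\lambda&=\sum w\int_{\max\alpha=a}J\prod_v\lambda(\alpha_v)\prod_e\alpha_ez(\alpha_e)\,dt,\label{flowV}\\
\nabla(1/f)&=\sum w\int J\prod_v\lambda(\alpha_v)\prod_e\alpha_ez(\alpha_e)\,dt.\label{flowS}
\end{align}
Moreover $u$ is regular.
\end{lem}

\begin{proof}
Tadpoles vanish, so Dyson's equation says that $q^2(1-1/f)$ is the sum over propagator skeletons of $w\,x_0^k\int U^{-2+\eps}(e^{-q^2R}-1)\prod z(\alpha_e)d\alpha_e$. The subtracted $1$ performs the analytic continuation in the overall scale. Differentiating this equation and the definition of $\lambda$ gives both identities with $\varphi_\varnothing$ in place of $J$ and $x_0$ in place of $\lambda(\alpha_v)$.

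Now expand each $\lambda(\alpha_v)$ in the stated right-hand sides. All terms converge for small $\eps>0$, since the subdivergences are logarithmic. Inserting a graph at $v$ with resistances below $\alpha_v$ creates a divergent cluster. So a term consists of a skeleton, a forest $F\subset\cH$, and a set $F'$ of minimal members of $F$, namely those that were inserted. Its integrand is $(-1)^{|F|-|F'|}\varphi_F$. The sum over $F'$ vanishes unless $F=\varnothing$, which proves the identities.

Multiply \eqref{flowS} by $z(a)$. The left side is regular. Write the right side in terms of $u(\alpha_v)=(\alpha_v/a)^\nabla u$ and the regular ratios $z(\alpha)/z(a)$. By Lemma~\ref{major}, the integrals at each order converge near $\eps=0$. Suppose the coefficients $u_i$ of $u$ are holomorphic for $i<k$. In the coefficient of $x^{k+1}$, the only term involving $u_k$ comes from the graphs with two vertices. It is $u_k$ times an integral that is positive at $\eps=0$. So $u_k$ is holomorphic too.
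\end{proof}

\subsection{The fixed point equations}

Let $Y=(\eps,\zeta,\omega,\dot\zeta)$ be four small complex parameters, and put
\[
\Theta=(\omega-2\dot\zeta)\sum_v\frac{\alpha_v^\omega-1}\omega+\dot\zeta\sum_e\frac{\alpha_e^\omega-1}\omega .
\]
Summing over vertex skeletons with $k$ vertices, define
\[
B_k=\sum w\int\tilde J\,dt,\qquad \dot B_k=\sum w\int\tilde J\,(k-1+\Theta)\,dt .
\]
Define $S_k$ and $\dot S_k$ in the same way from propagator skeletons, with $k+\Theta$ in the second. By Lemma~\ref{major} all these functions are holomorphic on a ball $|Y|\le c$ independent of $k$.

\begin{proposition}\label{equations}
There are formal power series $x(u)=u-b_2(1-\log2)u^2+\cdots$ and $Y(u)=(-b_2,0,b_2,0)u+\cdots$ such that $\eps=-b(x)/x$, $\omega=-x\,d\eps/dx$, and
\begin{align*}
-\eps-2\zeta&=\sum_{k\ge2}u^{k-1}B_k,&-\zeta/\Pi(\zeta)&=\sum_{k\ge2}u^kS_k,\\
\omega-2\dot\zeta&=\sum_{k\ge2}u^{k-1}\dot B_k,&-\dot\zeta\,E(\zeta,\omega)&=\sum_{k\ge2}u^k\dot S_k .
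\end{align*}
Here $E$ is holomorphic near the origin and $E(0,0)=1$.
\end{proposition}

\begin{proof}
Divide \eqref{flowV} by $\lambda(a)$, multiply \eqref{flowS} by $z(a)$, and rescale $\alpha$ by $a$. A graph then carries $u^{k-1}$ or $u^k$ respectively, times ratios
\[
\lambda(a\alpha)/\lambda(a)=\alpha^{\nabla+\nabla\lambda/\lambda}1,\qquad z(a\alpha)/z(a)=\alpha^{\nabla+\nabla z/z}1 .
\]
The series $\nabla\lambda/\lambda=\nabla u/u-\eps-2\nabla z/z$ is regular. So we have two identities in $\mathbb C[[\eps,x]]=\mathbb C[[\eps,u]]$.

The vector field $\nabla$ vanishes on the curve $\eps=-b(x)/x$. Its eigenvalue there is $\omega=\eps+b'(x)=-x\,d\eps/dx$, in any coordinate. Write the curve as $u=u_*(\eps)$ and substitute $u=u_*(1+\delta)$ with $\delta^2=0$. Then $\nabla$ becomes $\omega\delta\,\partial_\delta$. Write $\zeta+\dot\zeta\delta$ for the image of $\nabla z/z$. The image of $\nabla\lambda/\lambda$ is $-\eps-2\zeta+(\omega-2\dot\zeta)\delta$. For any $g$ holomorphic at $0$,
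\[
g(\nabla+\zeta+\dot\zeta\delta)1=g(\zeta)+\dot\zeta\delta\,\frac{g(\zeta+\omega)-g(\zeta)}\omega .
\]
This formula, and its analogue for $\lambda$, evaluate the ratios above. It also evaluates $f/z$ and $\nabla f/z$, for which $g(s)$ is $\Pi(s)$ and $s\Pi(s)$. The terms of order $\delta^0$ and $\delta^1$ are the four equations. Finally parametrize the curve by $u_*$, and use Example~\ref{oneloop}.
\end{proof}

\section{The shape of a large primitive graph}\label{shape}

\subsection{The instanton tree}

Let $\PP_n$ be the probability measure $w(\Gamma)I_\Gamma\,dt/p_n$ on primitive graphs with $n$ vertices. We add positions $\xi_v\in\R^4$, and write $\xi_e$ for the difference along $e$. By the matrix-tree theorem, $I_\Gamma\,dt$ is the marginal of
\[
\pi^2\prod_v\frac{d\xi_v}{\pi^2}\prod_ee^{-|\xi_e|^2/\alpha_e}\,d(1/\alpha_e),
\]
taken modulo translations and dilations. We fix these by asking that the first edge have its first endpoint in $[0,1]^4$ and satisfy $0\le\log|\xi_e|^2\le1$. So the positions have density proportional to $\prod|\xi_e|^{-2}$. Given the positions, the $1/\alpha_e$ are independent exponential variables with rates $|\xi_e|^2$.

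The instanton $\psi$ satisfies
\begin{equation}\label{psi}
\int\psi^4=\frac{\pi^2}6,\qquad\int\frac{\psi(\xi')^3}{|\xi-\xi'|^2}\,d\xi'=\frac{\pi^2}2\psi(\xi).
\end{equation}

\begin{defi}
The \emph{instanton tree} is the $4$-regular tree, with half-edges numbered at random and with the following marks. The positions form the stationary Markov chain in which two adjacent positions have density proportional to $\psi(\xi)^3|\xi-\xi'|^{-2}\psi(\xi')^3$. The resistances are drawn from the positions as above.

A sequence of primitive graphs with marks $(\xi,t)$ and $n\to\infty$ is \emph{typical} if it satisfies two conditions. After suitable translations and dilations, the neighbourhood of a uniform vertex converges in law to the instanton tree. Also, the value of $\osc_v$ at a uniform vertex is uniformly integrable.
\end{defi}

\begin{theo}\label{typical}
If a property invariant under translations and dilations holds eventually along every typical sequence, then it fails with $\PP_n$-probability at most $e^{-cn}$ for some $c>0$ and all large $n$.
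\end{theo}

We then say that the property holds \emph{overwhelmingly}.

\subsection{Proof of Theorem~\ref{typical}}

Call an event \emph{negligible} if its probability is exponentially small. By a diagonal argument it suffices to show, for each $\eta>0$, that the following events are negligible.
\begin{itemize}
\item[(i)] For a given finite list of bounded continuous local functions, no translation and dilation brings all their averages within $\eta$ of their means on the instanton tree.
\item[(ii)] $\sum_v(\osc_v-L)_+>\eta n$, for a suitable constant $L$.
\end{itemize}
Let $Z(\Gamma)=\int\prod_eK\prod_vd\xi_v$, with the above condition on the first edge. Then $\cP(\Gamma)$ is a constant times $(3/2)^nZ(\Gamma)$. There are $(4n/e)^{2n}e^{o(n)}$ graphs, and
\begin{equation}\label{annealed}
p_n=n!\,e^{o(n)}(4n/e)^{-2n}\sum_{\Gamma\text{ primitive}}N^{s(\Gamma)}Z(\Gamma).
\end{equation}

\emph{Step 1: $p_n\ge n!\,e^{-o(n)}$.}
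Truncate the integral $|\xi|^{-2}=\int_0^\infty e^{-y|\xi|^2}dy$, restrict to a large ball, and apply Mercer's theorem. This gives a positive semidefinite continuous kernel $K_0$ of finite rank, with $0<c\le K_0\le K$, whose norm $\nu$ from $L^{4/3}$ to $L^4$ is as close to $1$ as we wish. For a uniform matching of $4n$ half-edges, let $Z_0$ be the integral of $\prod_eK_0$ over all positions in the ball.

By Wick's theorem $(4n-1)!!\,\E Z_0=\E\|\phi\|_4^{4n}$, where $\phi$ is Gaussian with covariance $K_0$. Testing $\phi$ against a maximizer gives $\E Z_0\ge\nu^{2n}$. The same formula with $K_0\otimes K_0$ computes $\E Z_0^2$. This kernel has norm $\nu^2$ by Minkowski's inequality, so its field satisfies $\|\phi\|_4\le\nu|g|$ for a standard Gaussian vector $g$ of fixed dimension. Hence $\E Z_0^2\le n^C\nu^{4n}$.

The Paley-Zygmund inequality and the concentration of $\log Z_0$ now give $Z_0\ge\nu^{2n}e^{-o(n)}$ with probability tending to $1$. Cutting two edges and restricting two positions changes $Z_0$ by a bounded factor. With probability bounded below, the resulting graph is primitive and has $o(n)$ short cycles, hence $s(\Gamma)=o(n)$. The claim follows from \eqref{annealed}.

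\smallskip
\emph{Step 2: labels.}
Fix a small $\delta>0$. In Steps 2 to 4 the constants may depend on $\delta$. A \emph{label} $a=(Q_a,Q_{\bar a})$ is a maximal pair of dyadic cubes, of equal side $2^{-j(a)}$, whose distance is at least $20/\delta$ times that side. We write $\bar a$ for the reversed pair, and call $j(a)$ the \emph{index}. The labels partition the complement of the diagonal in $\R^4\times\R^4$. Each half-edge thus gets a label, whose first cube contains its vertex. Put $\phi_a=(\sup_{Q_a\times Q_{\bar a}}K)^{1/2}1_{Q_a}$. Then
\[
K\le\sum_a\phi_a\otimes\phi_{\bar a}\le(1+\delta)K,\qquad \|\phi_a\|_4\ge c .
\]
Give the external legs the least index $j_0$ that occurs. Let $D_v$ be the sum, over the four half-edges at $v$, of the largest index at $v$ minus their index. The integral of $\prod\phi_a$ over $\xi_v$ is at most $C2^{-D_v}$, times $2^{-j_0}$ for each external leg.

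We need the following counting estimate. Declare some pairs $\{a,\bar a\}$ that occur to be \emph{heavy}, and call the edges with other labels \emph{light}. The \emph{nodes} are the heavy pairs and the light edges. Let $V_*$ be a set containing the terminals and the endpoints of the light edges. For each $4$-tuple of heavy labels, let it also contain six vertices carrying that tuple, or all of them if there are fewer. The \emph{pattern} records $V_*$, the external legs, the node of the first edge, and the oriented node of each half-edge at $V_*$. It does not record the labels of the nodes. We claim that, summing over the labellings of a fixed pattern that come from primitive graphs,
\begin{equation}\label{count}
\sum2^{-4j_0}\prod_{v\in V_*}2^{-5D_v/6}\le C^{|V_*|}.
\end{equation}

Join two nodes if they meet at a vertex. Fix the indices, and let $k_j$ be the number of components formed by the nodes of index at least $j$. For $j>j_0$ each component contains a proper subgraph, so its vertices carry at least six half-edges of index below $j$. By the choice of $V_*$, six of them lie at $V_*$. Hence $6\sum_{j>j_0}k_j\le\sum_{V_*}D_v$.

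Take a spanning tree of the nodes that is connected on all these components. Root it at the node of the first edge, which has $O(1)$ possible labels. Given the label of a parent of index $j$, a child of index $j'$ has at most $C16^{(j'-j)_+}$ possible labels. The sum of the $(j'-j)_+$ counts the components not containing the root, so it is $\sum k_j+j_0+O(1)$. The terms with given indices therefore add up to at most $C^{|V_*|}\prod2^{-D_v/6}$. Summing over the differences of adjacent indices proves \eqref{count}.

\smallskip
\emph{Step 3: few labels carry most edges.}
Apply \eqref{count} with no heavy pairs. With Step 1, it shows that $\sum_vD_v>An$ is negligible for some constant $A$. By \eqref{holder} we may also neglect any set of graphs that forms a proportion at most $e^{-A'n}$ of all graphs, if $A'$ is large. This applies to graphs with $s(\Gamma)>\delta n$. Indeed these have linearly many disjoint cycles of bounded length, and the expected number of sets of $i$ such cycles is at most $C^i/i!$.

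Let $n_a=n_{\bar a}$ be the number of half-edges labelled $a$. Put $\mu_a=n_a/4n$ and $\mathcal S=-\sum\mu_a\log\mu_a$. Reading the labels along a walk that covers each edge twice shows that at most $C^n$ vectors $(n_a)$ occur with $\sum D_v\le An$. For each vector, the number of graphs admitting such a labelling is at most
\[
C^n(4n)^{2n}\sum\prod_h\mu_{a(h)}^{1/2}\le C^n(4n)^{2n}e^{-n\mathcal S}\,2^{5An}\sum\prod_v2^{-5D_v}\prod_{h\text{ at }v}\mu_{a(h)}^{1/4}.
\]
The sums are over labellings of half-edges whose cubes meet at each vertex. At each non-terminal vertex, bound the geometric mean of the four $\mu_a$ by their arithmetic mean. Given one label and the indices, there are at most $C2^{4D_v}$ choices for the others. The terminals contribute a polynomial factor, so the last sum is at most $C^n$. We may therefore assume that $\mathcal S$ is bounded.

Let $L_n\to\infty$ be arbitrary. Order the pairs by decreasing frequency, and let $l(H)$ be the number of edges outside the first $H$ pairs. The $i$th pair has $\mu_a\le1/i$, so $\sum_{H\ge2}l(H)/H=O(n)$. Since $\sum1/(H\log H)$ diverges, some $H$ between $2$ and $\min(L_n,\log n)$ has $l(H)\log H=o(n)$, uniformly. Declare the first $H$ pairs heavy. Take $V_*$ as small as possible subject to containing also all vertices with $D_v>L_n$. Then $|V_*|\log H=o(n)$. So the number of choices of a pattern with $l$ light edges, and of the numbers $n_a$ for heavy labels, is at most $n^le^{o(n)}$.

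\smallskip
\emph{Step 4: summing over the heavy edges.}
Fix such a choice and the labels of the nodes. From now on $a$ runs over heavy labels. Among positive $y_a$ with $y_ay_{\bar a}=\mu_a$, choose those minimizing the $L^4$ norm of $\Phi=\sum y_a\phi_a$. Put $\kappa_a=\langle\phi_a,\Phi^3\rangle\langle\phi_{\bar a},\Phi^3\rangle$. At the minimum $y_a\langle\phi_a,\Phi^3\rangle=\sqrt{\mu_a\kappa_a}$, so
\begin{equation}\label{chain}
\|\Phi\|_4^4=\sum_a\sqrt{\mu_a\kappa_a}\le\Big(\sum_a\kappa_a\Big)^{1/2}\le\sqrt{(1+\delta)\langle\Phi^3,K\Phi^3\rangle}\le\sqrt{1+\delta}\,\|\Phi\|_4^3 .
\end{equation}
In particular $\|\Phi\|_4\le\sqrt{1+\delta}$ and $y_a\le C$.

Consider the following auxiliary model. The vertices outside $V_*$ get independent positions with density proportional to $\Phi^4$. Each half-edge at $\xi$ independently gets the label $a$ with probability $y_a\phi_a(\xi)/\Phi(\xi)$. Then, including the half-edges at $V_*$, we choose a uniform maximum matching between the labels $a$ and $\bar a$. Resistances are drawn as before.

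Multiply and divide by $y_a$ at each heavy half-edge. The sum over the remaining labels, positions and matchings, restricted to an event, is then at most
\[
C^{|V_*|}\,\|\Phi\|_4^{4(n-|V_*|)}\prod_{\{a,\bar a\}}\frac{n_a!}{\mu_a^{n_a}}
\]
times the probability of the event in the auxiliary model. The product is at most $(4n/e)^{2n-l}e^{o(n)}$. Now use \eqref{annealed}, \eqref{count} and Step 1. Apart from negligible terms, the $\PP_n$-probability of the event is at most
\begin{equation}\label{compareprob}
\max(1,N)^{\delta n}e^{o(n)}\sup\Big(\|\Phi\|_4^{4(n-|V_*|)}\;2^{-\sum_{V_*}D_v/6}\;\PP_{\rm aux}(\text{event})\Big).
\end{equation}

\smallskip
\emph{Step 5: conclusion.}
If $\delta$ is small in terms of $\eta$, then \eqref{compareprob} shows that $\sum_v(D_v-L_n)_+>\eta n$ is negligible, at a rate independent of the sequence $L_n$. So it is negligible for some constant $L$. Now $\osc_v$ is at most $C(1+D_v)$ plus the absolute logarithms of the standard exponential variables at $v$, with $C$ independent of $\delta$. These logarithms have exponential tails, and (ii) follows.

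For (i), we may assume by \eqref{compareprob} that $\|\Phi\|_4\ge1-\sqrt\delta$. All terms of \eqref{chain} then tend to $1$ as $\delta\to0$. So, after a translation and dilation, $\Phi^3$ is close in $L^{4/3}$ to the normalized $\psi^3$. Also $\sum(\sqrt{\mu_a}-\sqrt{\kappa_a})^2\to0$. Hence the symmetric probability density
\[
\|\Phi\|_4^{-4}\sum_a\sqrt{\mu_a/\kappa_a}\;\phi_a\Phi^3\otimes\phi_{\bar a}\Phi^3
\]
is close in $L^1$ to the edge density of the instanton tree.

In the auxiliary model the labels $a$ and $\bar a$ are equally likely, and $H\le\log n$. So the neighbourhood of a uniform vertex is, up to $o(1)$ in total variation, the Markov chain on the tree with this edge density. The local averages in (i) thus have means within $\eta/2$ of the desired ones when $\delta$ is small. A switching changes these averages by $O(1/n)$. So does resampling one vertex, since the two matchings can be coupled to differ in $O(1)$ edges. Azuma's inequality gives $\PP_{\rm aux}\le e^{-cn}$ with $c$ independent of $\delta$. Taking $\delta$ small in \eqref{compareprob} proves (i). \qed

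\subsection{Resistances on the tree}

Mark the $4$-regular tree with random resistances whose law is invariant under automorphisms and satisfies $\E\alpha^{\pm3/4}<\infty$. Let $h$ be a half-edge at $v$, on an edge $e=\{h,h'\}$. Consider the series and parallel laws
\begin{equation}\label{cavity}
1/m_h=\alpha_e+1/G_{h'},\qquad G_h=M_v-m_h,\qquad M_v=\sum_{h\text{ at }v}m_h .
\end{equation}
The \emph{wired} solution is the limit of the conductances obtained by grounding all vertices at distance $r\to\infty$. It is the largest solution. The uniform flow gives $1/G_h\le\sum_i9^{-i}\sum\alpha_e$, where the inner sum has $3^i$ terms. So $\E G_h^{\pm3/4}\le C\E\alpha^{\mp3/4}$.

Put $\Delta_e=G_h+G_{h'}+\alpha_eG_hG_{h'}$ and $\chi_e=(G_h+G_{h'})/\Delta_e$. Then
\begin{equation}\label{delta}
M_v=\Delta_e/(1+\alpha_eG_{h'}),\qquad m_h/M_v=G_{h'}/\Delta_e .
\end{equation}

\begin{lem}\label{wired}
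The wired solution is the only positive solution of \eqref{cavity} whose joint law with $\alpha$ is invariant. Suppose that vertex skeletons converge locally to the marked tree. Then at a uniform vertex $v$, jointly with the marks,
\[
R_{v,A}\longrightarrow\Big(\sum_{h\in A}m_h\Big)^{-1}+\Big(\sum_{h\notin A}m_h\Big)^{-1}\quad\text{in law}.
\]
The unit current between the two halves of $v$ is approximated in energy, in probability, by that of a large wired ball.
\end{lem}

\begin{proof}
We use the expected degree argument for spanning forests, as in \cite{AL}. For any invariant solution $\E[m_h/M_v]=1/4$, so $\E\chi_e=1/2$ by \eqref{delta}. Since $\chi_e$ is strictly decreasing in $G_h$ and $G_{h'}$, the solution equals the largest one.

In a finite graph, let $\chi_e$ be the probability that $e$ lies in the weighted spanning tree. It is the squared norm of the projection of the unit vector of $e$ on the space of gradients, which is the orthogonal complement of the cycles. Its average over the edges is $(n-1)/(2n-2)=1/2$. Now project only on gradients of functions supported within distance $r$ of $e$. The squared norm has average tending to $1/2$ as $n\to\infty$ and then $r\to\infty$. By Pythagoras, the two projections are close in norm for most edges. Apply this to the edges at $v$.
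\end{proof}

\begin{lem}\label{dirichlet}
On the instanton tree, $\E\alpha^{\pm3/4}<\infty$, and the four ratios $m_h/M_v$ at a vertex are uniformly distributed on the simplex.
\end{lem}

\begin{proof}
The moment bounds follow from the edge density. Take a finite subtree with all degrees $1$ or $4$. Since $2\psi(\xi)^3=\int_0^\infty G^2e^{-G(1+|\xi|^2)}dG$, its law is a marginal of the law with density proportional to
\[
\prod_ee^{-|\xi_e|^2/\alpha_e}\prod_{\text{leaves}}G^2e^{-G(1+|\xi|^2)}
\]
in the variables $\xi$, $1/\alpha$, $G$. Integrate out the position of a leaf adjacent to $v$. This gives $\pi^2G^2(G+1/\alpha)^{-2}e^{-G-m|\xi_v|^2}$, where $1/m=\alpha+1/G$. Change variable from $1/\alpha$ to $m$, and integrate over $G>m$. The result is $\pi^2e^{-m(1+|\xi_v|^2)}dm$.

The sum of three such variables $m$ again has the weight of a leaf. So these laws are consistent, and they define an invariant positive solution of \eqref{cavity}. By Lemma~\ref{wired} it is the wired one. Given $\xi_v$, the four $m_h$ are independent exponentials with the same rate.
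\end{proof}

Put $\kappa=\E\log(\alpha_vM_v)$ on the instanton tree. This constant will cancel. To \emph{remove} a non-terminal vertex means to delete it and join its edges along the strands.

\begin{proposition}\label{lln}
Along every typical sequence the following hold.

(a) $\Omega/n$ converges, and $\diam(\Gamma)$ and $\max t-\min t$ are $o(n)$.

(b) For each $A$, the variable $\log(R_{v,A}/\alpha_v)$ at a uniform non-terminal vertex converges in law and is uniformly integrable. If $|A|=2$, its mean tends to $5/3-\kappa$.

(c) With $\max t=0$, we have $\frac1n(\log U_\Gamma-\sum_vt_v)\to3-\kappa$.

(d) For all but $o(n)$ vertices $v$, removing $v$ gives a primitive graph.
\end{proposition}

\begin{proof}
(a) A geodesic has $O(r3^{-r}n)$ vertices whose $r$-ball is a regular tree, and $o(n)$ others. So the diameter is $o(n)$. Now sum $\osc_v$ along a geodesic and use uniform integrability.

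For (b) and (c), normalize $t$ so that it converges locally, and let $t^L$ be its truncation to $[-L,L]$. By tightness and uniform integrability,
\begin{equation}\label{clip}
\Omega(t-t^L)/n\to0\quad\text{as }n,L\to\infty .
\end{equation}

(b) We show that $\sum_B\log(R_{v,A}/\alpha_v)\le o(n)$ whenever $|B|=o(n)$. This gives uniform integrability, since the terms are bounded below by \eqref{gram}.

Suppose that splitting $B'\subset B$ leaves $d\ge2$ components. By primitivity, a component with $n'$ vertices has at most $2n'-3$ edges, so $3d\le2|B'|+2$. The rank of the $\ell_v$ with $v\in B'$ is $|B'|-d+1$, hence at least $|B'|/3$ for any $d$. By Edmonds' theorem \cite{Ed}, $B$ is a union of three independent sets. So we may assume that $\Gamma^B$ is connected.

The Gram determinant of the $\ell_v$ is $U_{\Gamma^B}/U_\Gamma$. To see this, join the two halves of each $v$ by a large resistance and use \eqref{schur}. By Hadamard's inequality,
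\[
\sum_B\log(R_{v,A}/\alpha_v)\le\Lambda_\varnothing(t)-\Lambda_B(t)+o(n).
\]
Let $L\to\infty$ with $L|B|=o(n)$. Replacing $t$ by $t^L$ costs $o(n)$, by Lemma~\ref{power}(b) and \eqref{clip}. Replacing $t^L$ by $0$ changes the Gram determinant by a factor $e^{O(L|B|)}$. At $t=0$, both graphs have $(27/8)^ne^{o(n)}$ spanning trees. This proves the bound.

For $|A|=2$, Lemmas~\ref{wired} and~\ref{dirichlet} give the limit $R_{v,A}=1/(M_vy(1-y))$, where $y$ has density $6y(1-y)$. Since $\E\log y=-5/6$, the mean is as stated.

(c) Consider the Bethe functional
\[
\mathcal B=\E\Big[\log M_v+\sum_{h\text{ at }v}\log(1+\alpha_eG_{h'})\Big]-2\E\log\Delta_e=2\E\log\Delta_e-3\E\log M_v .
\]
Regard the bracket as a function of the four pairs $(\alpha_e,G_{h'})$. Its partial derivatives are $G_hG_{h'}/\Delta_e$ and $(1+\alpha_eG_h)/\Delta_e$, the same as those of $\log\Delta_e$.

Use the marks $st^L$ with $0\le s\le1$. Each $\log G_h$ is $L$-Lipschitz in $s$. By invariance, the terms in $d\mathcal B/ds$ coming from the $G_h$ cancel. Hence $d\mathcal B/ds=2\E[(1-\chi_e)t^L_e]$ almost everywhere. By the proof of Lemma~\ref{wired}, this is the limit of $\frac1n\frac d{ds}\log U_\Gamma$. At $s=0$ we have $G_h=2$ and $\mathcal B=\log(27/8)$. So $\frac1n\log U_\Gamma(t^L)\to\mathcal B(t^L)$.

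As $L\to\infty$, the moment bounds and the uniqueness in Lemma~\ref{wired} give $\mathcal B(t^L)\to\mathcal B(t)$. By Lemma~\ref{power}(b) and \eqref{clip}, $\Lambda_\varnothing(t)/n\to\mathcal B(t)-\E t_e$. By (a) and uniform integrability, $\frac1n(\frac12\sum t_e-\sum t_v+\max t)\to\E t_e-\E t_v$. So the limit in (c) is $\mathcal B(t)-\E t_v$.

By \eqref{delta}, $\E\log\Delta_e=\E\log M_v+\E\log\frac{1-y}y$, where $y=m_h/M_v$ has density $3(1-y)^2$. The last mean is $3/2$. Thus $\mathcal B(t)=3-\E\log M_v$.

(d) Let $v$ have a tree-like neighbourhood, and suppose that removing it creates a vertex set $X$ violating primitivity. In $\Gamma$, both $X$ and $X\cup\{v\}$ have at least six legs. So $X$ contains both ends of one new edge and neither end of the other. Then at most four edges of $\Gamma-v$ separate the two halves of $v$. Apply Lemma~\ref{wired} with $t=0$. For most $v$, the unit current between these halves is at most $1/6+o(1)$ on every edge of $\Gamma-v$, so four edges cannot carry it.
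\end{proof}

\begin{cor}\label{ratio}
We have $p_{n+1}\sim n\,p_n$.
\end{cor}

\begin{proof}
Let $X_n=n!\,24^np_n$. Join two vertex-disjoint oriented edges of a primitive graph at a new vertex $n+1$. This can be done in $(16+o(1))n^2$ ways. It is injective, and it preserves primitivity and $s(\Gamma)$. It multiplies the integrand of the period by
\[
\Xi=|\xi_1-\xi_2|^2|\xi_3-\xi_4|^2\int\prod_{i=1}^4|\xi-\xi_i|^{-2}\,\frac{d\xi}{\pi^2}.
\]
By \eqref{psi}, $\E\,\Xi=3/2$ for two independent edges of the instanton tree. Theorem~\ref{typical} and Fatou's lemma give $X_{n+1}\ge(24-o(1))n^2X_n$. For the four neighbours of a vertex of the instanton tree, $\E\,\Xi^{-1}=2/3$. With Proposition~\ref{lln}(d), the same argument gives $16n^2X_n\ge(2/3-o(1))X_{n+1}$.
\end{proof}

\section{Dominance in the fixed point expansion}\label{dominance}

\subsection{Only bubbles survive}

A vertex skeleton is \emph{plain} if it comes from a primitive graph $\Gamma$, other than a bubble, by inserting one bubble at each of some non-terminal vertices. These bubbles are its only divergent subgraphs, because completing a bubble never increases the number of legs of a vertex set. For a non-terminal vertex of $\Gamma$ put $q_v=\min_A\alpha_v/(8R_{v,A})$.

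\begin{proposition}\label{mass}
The total mass of $\bW_k$ is $O(p_k)$. For every $\eta>0$ there is $L$ such that, for large $k$, all but $\eta p_k$ of this mass is on plain skeletons satisfying the following conditions. There are at most $L$ bubbles. A bubble inserted at $v$ has $q_v\ge1/L$, and its edges have $|t_e-t_v|\le L$, with $t_v$ taken in $\Gamma$. We may also impose on $\Gamma$ any property that holds overwhelmingly.
\end{proposition}

\begin{theo}\label{coefficients}
For $|Y|\le c$ and large $k$, the numbers $k|B_k|$, $|\dot B_k|$, $|S_k|$ and $|\dot S_k|/k$ are at most $Ckp_ke^{Ck|Y|}$. At $Y=(-s,0,s,0)/k$, for fixed complex $s$, we have $S_k=o(kp_k)$, $\dot S_k=o(k^2p_k)$ and
\[
\lim\frac{B_k}{p_k}=\lim\frac{\dot B_k}{kp_k}=\exp\Big(b_2\big(\tfrac53-\kappa+\log2\big)-s(3-\kappa)\Big).
\]
\end{theo}

\begin{proof}[Proof, assuming Proposition~\ref{mass}]
By \eqref{crude}, $\int e^{\Omega/12}d\bW_k\le C^kp_k$. H\"older's inequality gives $\int e^{\theta\Omega}d\bW_k\le Cp_ke^{C\theta k}$ for $0\le\theta\le1/12$. Since $|\Theta|\le Cke^{C|Y|\max|t_e|}$, the bounds follow from Lemma~\ref{major}.

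When $|Y|=O(1/k)$, Cauchy-Schwarz shows that the part excluded by Proposition~\ref{mass} causes a relative error $O(\sqrt\eta)$. On the rest we may use Proposition~\ref{lln}. By part (a), $\diam(G)=o(k)$, which settles $S_k$ and $\dot S_k$. Also $\Theta=o(k)$, which reduces $\dot B_k$ to $B_k$. By part (c), each term of $\tilde J$ is its value at $\eps=0$ times $e^{-s(3-\kappa)}+o(1)$.

Consider $r$ bubbles, at $\eps=0$. A bubble with resistances $\alpha,\alpha'$ has $r_v=\frac{\alpha\alpha'}{\alpha+\alpha'}\ell_{v,A}^2$ with $|A|=2$. By \eqref{gram}, $\sum_{v,v'}Q_{vv'}^2\le k$. So for all but $o(k^r)$ choices of the vertices, the determinant in \eqref{schur} is the product of its diagonal terms up to $o(1)$. The subtractions then factor, and each bubble contributes
\[
\int\frac{d\alpha\,d\alpha'}{(\alpha+\alpha')^2}\Big[\Big(1+\frac{\alpha\alpha'}{(\alpha+\alpha')R_{v,A}}\Big)^{-2}-1_{\max(\alpha,\alpha')<\alpha_v}\Big],
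\]
truncated as in Proposition~\ref{mass}. Putting $y=\alpha/(\alpha+\alpha')$, the untruncated integral is
\[
\int_0^1\Big(\log\frac{R_{v,A}\max(y,1-y)}{\alpha_v\,y(1-y)}-1\Big)dy=\log\frac{2R_{v,A}}{\alpha_v}.
\]
The integral of the absolute value is at most $C+|\log(R_{v,A}/\alpha_v)|$. By Corollary~\ref{ratio}, $\binom{k-r}rp_{k-r}/p_k\to1/r!$. Let $k\to\infty$ using Proposition~\ref{lln}(b), sum over $r\le L$, and let $L\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{mass}}

Extend $\cH$ to a maximal forest $F$. Suppose it has $j+1$ pieces, and that a largest piece $\Gamma$ has $n=k-m$ vertices. The case $j=0$ has mass $p_k$, so let $1\le j\le m$. We sum over all $G$, $F$ and $\cH\subset F$. Note that $W_G\le C^jI_F$, and that $I_F$ is the product of $I$ over the pieces.

\smallskip
\emph{Step 1: there is one large piece.}
As coordinates take $t$ modulo shift on each piece, and $j$ differences between adjacent edges of different pieces. Interpolate between $W_G\le C^jI_F$ and \eqref{crude}, giving the latter the exponent $\theta=j/4k$. By \eqref{holder},
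\[
\int W_G\,dt\le(Ck/j)^j\prod_{\text{pieces}}\cP .
\]
The insertion rule turns the sum over $(G,F)$ into a sum over plane trees with $k$ leaves and $j+1$ internal nodes, whose degrees $k_i$ are the sizes of the pieces. There are at most $(Ck/j)^{2j}$ such trees. The mass for a given $j$ is thus at most $(Ck/j)^{3j}\max\prod p_{k_i}$, where $\sum(k_i-1)=k-1$.

Fix $\delta>0$. By Corollary~\ref{ratio}, $p_k=(k-1)!\,e^{o(k)}$. If $m\ge\delta k$, then $(k-1)!/\prod(k_i-1)!\ge\max(j!,e^{ck})$, with $c$ depending on $\delta$. Use $j!$ when $j>k/\sqrt{\log k}$ and $e^{ck}$ otherwise. This shows that $m\ge\delta k$ has mass $o(p_k)$.

Next let $m\le\delta k$, and restrict $\Gamma$ to an event of $\PP_n$-probability at most $e^{-cn}$. Cauchy-Schwarz improves the estimate by a factor $C^je^{-cn/2}$. If $\delta$ is small, the total is again $o(p_k)$. So we may assume that $m/k$ is as small as we like, and that $\Gamma$ has any given overwhelming property.

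\smallskip
\emph{Step 2: the scale of an insertion is confined.}
A \emph{site} is a non-terminal vertex $v$ of $\Gamma$ at which some $\gamma_v\in F$ is inserted. Let there be $r$ sites. Let $\bar\gamma_v$ be $\gamma_v$ with the members of $\cH$ properly inside it contracted. Let $\tau_v$ be the first level at which all terminals of $\bar\gamma_v$ lie in one cluster. Put $s_v=\tau_v-t_v$, with $t_v$ taken in $\Gamma$.

Just below $\tau_v$, some cut separates the terminals using only edges of resistance at least $e^{\tau_v}$. So, for some $A$, the energy form of $\bar\gamma_v$ is at least $d_v\,\alpha_v\ell_{v,A}^2/8$, where $d_v=1_{s_v>0}\,e^{s_v}/|E(\gamma_v)|$.

Above $\tau_v$ the cluster of the terminals has at least six legs, until it is all of $\bar\gamma_v$. By Lemma~\ref{power}(a), $I_{\bar\gamma_v}\le\exp(\tau_v-\max_{\gamma_v}t)$. If $\gamma_v\notin\cH$ then $\max_{\gamma_v}t>t_v$. If $\gamma_v\in\cH$ then $s_v<0$ and $\rho_{\gamma_v}\le|E(\gamma_v)|\exp(\max_{\gamma_v}t-t_v)$.

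Now enlarge $\cH$ by all members of $F$ not contained in any $\gamma_v$, which can only increase $I_{\cH}$. Apply \eqref{schur} to the piece containing $\Gamma$. Bound the $I_{\bar\gamma_v}$ as above, and all other pieces by $1$. With $D={\rm diag}(d_v)$ and $Q$ as in \eqref{gram}, we get
\begin{equation}\label{local}
W_G\le C^mI_\Gamma\,\det(1+DQ)^{-2}\prod_{\text{sites}}e^{-(s_v)_-}.
\end{equation}

Let $X$ be the determinantal process with kernel $Q$. Then $\det(1+DQ)=\E\prod_{v\in X}(1+d_v)$, which by Jensen's inequality is at least $\prod(1+d_v)^{q_v}$. The determinant is also at least $\max(1+q_vd_v)\ge\prod(1+q_vd_v)^{1/m}$. Taking the geometric mean of these two bounds,
\[
\int\det(1+DQ)^{-1}\prod e^{-(s_v)_-/2}ds_v\le C^m\prod L_v,\qquad L_v=\min\Big(\frac1{q_v},\,m+\log\frac1{q_v}\Big).
\]

\smallskip
\emph{Step 3: summation.}
As the $j$ scale coordinates, use the $r$ variables $s_v$ and $j-r$ differences $s'_i$ between adjacent edges. The latter connect the pieces within each $\gamma_v$, and connect the remaining pieces to $\Gamma$. The Jacobian is $1$, and $\sum|s'_i|\le3\Omega$. Interpolate between \eqref{local}, \eqref{crude} and $W_G\le C^jI_F$, with exponents $1/2$, $\theta=m/4k$ and $1/2-\theta$. Each $s'_i$ then contributes $Ck/m$.

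By \eqref{holder}, each piece other than $\Gamma$ contributes at most $C^{k_i}(k_i-2)!$ after summation. The product over these pieces is at most $C^mm^{m-j}$. Given the sites, they can be arranged in at most $C^m$ ways. Overwhelmingly $\Omega\le Cn$ on $\Gamma$, so $I_\Gamma^{-\theta}\le C^m$. Finally $p_n\le(C/k)^mp_k$. So if $\sum L_v\le\bar Ln$ over the non-terminal vertices, the mass for given $r\le j\le m$ is at most
\begin{equation}\label{sum}
p_k\,C^m\Big(\frac mk\Big)^{m-j}\Big(\frac1m\Big)^{j-r}\frac{\bar L^r}{r!}.
\end{equation}

Fix $\eta'>0$. By Proposition~\ref{lln}(b) there is $q>0$ such that, overwhelmingly, at most $\eta'n$ vertices have $q_v<q$ and $\sum\log(1/q_v)\le Cn$. So we can take $\bar L=1/q+\eta'm+C$. For $m_0\le m\le\eta'k$ with $m_0$ large, \eqref{sum} is at most $p_k(C\eta')^m$. This is summable when $\eta'$ is small. For fixed $m$, \eqref{sum} is $O(p_k)$, and it is $o(p_k)$ unless $j=m$. This proves the bound on the total mass and reduces us to fixed $j=m$.

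\smallskip
\emph{Step 4: every insertion is a bubble at a site.}
Fix $m$, and let $\Gamma$ run through a typical sequence. Normalize $t$ to vanish on some edge of $\Gamma$. Let $t'$ be obtained from $t$ by collapsing the interval $[\min_\Gamma t,\max_\Gamma t]$ of levels to $0$. By Proposition~\ref{lln}(a), $|t_e-t'_e|=o(n)$.

Keep in $U_{\cH}$ only the trees that agree with the minimal spanning tree of $G$ outside $\Gamma$. The edges of $\Gamma$ then contribute $U_{\Gamma'}$, for a minor $\Gamma'$ of $G$. Both $\Gamma$ and $\Gamma'$ arise from the subgraph of $G$ with these edges by $O(m)$ identifications of vertices. Each identification multiplies $U$ by $1$ or by an effective resistance, which is $e^{o(n)}$. Therefore $I_{\cH}\le e^{o(n)}I_\Gamma\,I^{\rm tr}(t')$. Since $\rho_\gamma\le2ke^{-\gap(\gamma)}$, Lemma~\ref{power}(a) gives
\[
W_G\le I_\Gamma\exp\Big(o(n)-c\sum|s'_i|\Big).
\]
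So for every $\eta''>0$ this bound holds overwhelmingly with $\eta''n$ in place of $o(n)$. Use it in Step 3 instead of \eqref{crude}, with $\theta=1/(\eta''n)$. Each $s'_i$ now contributes $C\eta''n$. Hence the mass is $o(p_k)$ unless $r=j=m$, which means that $G$ is plain.

By Proposition~\ref{lln}(b), the vertices with small $q_v$ make a small contribution to $\frac1n\sum L_v$. At the other vertices, the bounds of Steps 2 and 3 are uniformly integrable in the two variables $t_e-t_v$ of a bubble. This gives the remaining conditions. \qed

\section{Computation of the beta function}\label{final}

The following lemma is a variant of Bender's theorem \cite{Be}.

\begin{lem}\label{transfer}
Let $\nu_n>0$ satisfy $\nu_{n+1}\sim n\nu_n$. All series below vanish at $0$, and subscripts denote their coefficients.

(a) Let $F_j$ be holomorphic self-maps of $\mathbb C^d$ defined on a fixed ball about $0$, with $|F_j(Y)|\le C\nu_je^{Cj|Y|}$. Let $Y(u)$ solve $Y=\sum_{j\ge1}u^jF_j(Y)$. If $F_j(sY_1/j)/\nu_j\to\Psi(s)$ for all complex $s$, then $Y_n/\nu_n\to\Psi(1)$.

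(b) If $A_n=O(\nu_n)$ and $g$ is holomorphic at $0$, then $[u^n]g(A)=g'(0)A_n+o(\nu_n)$. Here $A$ may be vector-valued.

(c) If $A_n/\nu_n\to A_\infty$, and $x(u)=u-\sigma u^2+\cdots$ has $x_n=o(\nu_n)$, then $[x^n]A/\nu_n\to e^\sigma A_\infty$.
\end{lem}

\begin{proof}
(a) Keep only the terms with $j\le n/2$, and let $|u|\le5/n$. Since $\nu_j=j!\,e^{o(j)}$ and $5<2e$, the truncated map and its derivative are $O(1/n)$ on a small fixed ball. So it has a holomorphic fixed point $\tilde Y=Y_1u+O(n^{-2})$. Let $D(u)$ be the derivative there. Modulo $u^{n+1}$,
\[
Y=\tilde Y+(1-D)^{-1}\sum_{n/2<j\le n}u^jF_j(\tilde Y).
\]
By Cauchy's estimate, $|\tilde Y_n|\le(n/5)^n=o(\nu_n)$. The term $j=n-i$ contributes at most $C\nu_{n-i}(n/5)^i\le C(3/5)^i\nu_n$. For fixed $i$, its ratio to $\nu_n$ tends to $[s^i]\Psi$ by Vitali's theorem. Now sum over $i$.

(b) Truncate $A$ at degree $n/2$ and argue in the same way.

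(c) Write $u=x(1+Y)$ and $A=A_1u+xZ$. Then
\[
Y=-\sum_{j\ge1}x^jx_{j+1}(1+Y)^{j+1},\qquad Z=\sum_{j\ge1}x^jA_{j+1}(1+Y)^{j+1}.
\]
Here $Y_1=\sigma$, and we apply (a) with the sequence $\nu_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
At $s=b_2$ the constant $\kappa$ cancels in Theorem~\ref{coefficients}, and the limit there is
\[
A_\infty=\exp\big(b_2(\log2-\tfrac43)\big).
\]
Solve the equations of Proposition~\ref{equations} for the linear terms on their left sides. Apply Lemma~\ref{transfer}(a) to the first two with $\nu_n\sim p_{n+1}$, and to all four with $\nu_n\sim np_{n+1}$. Theorem~\ref{coefficients} and Corollary~\ref{ratio} supply the hypotheses, and we obtain
\begin{equation}\label{inu}
[u^n]\eps\sim-A_\infty\,p_{n+1},\qquad[u^n]\omega\sim A_\infty\,np_{n+1}.
\end{equation}
The relation $\omega=-x\,d\eps/dx$ gives
\[
u\frac d{du}\log\frac xu=-\frac{\eps'(u)+\omega/u}{\omega/u}.
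\]
The numerator vanishes at $0$. The two leading terms in \eqref{inu} cancel in it, so its $n$th coefficient is $o(np_{n+2})$. By Lemma~\ref{transfer}(b), the same holds for the quotient. Hence the $n$th coefficient of $\log(x/u)$ is $o(p_{n+2})$, and by (b) again $x_n=o(p_{n+1})$.

Now apply Lemma~\ref{transfer}(c) to $-\eps=b(x)/x$, with $\sigma=b_2(1-\log2)$. It gives
\[
\frac{\beta_k}{\beta_k^{\rm prim}}=\frac{[x^{k-1}](-\eps)}{p_k}\longrightarrow e^\sigma A_\infty=e^{-b_2/3}=e^{-(N+8)/18}.
\]
The second limit follows from Corollary~\ref{ratio}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{omega}]
The correction-to-scaling exponent is $-2\omega$. By \eqref{inu}, Lemma~\ref{transfer}(c) applies to $A=\omega$, with $-\eps(u)/b_2$ in place of $x(u)$. So $\omega_k$ is asymptotic to a nonzero constant times $(-b_2)^{-k}kp_{k+1}$.
\end{proof}

\section{Discussion}

\subsection{Comparison with earlier work}\label{compare}

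De Calan and Rivasseau \cite{CR} proved bounds of the form $C^kk!$ for renormalized $\phi^4$ theory. Magnen, Nicol\`o, Rivasseau and S\'en\'eor \cite{MNRS} proved an upper bound with the rate of Lipatov's instanton \cite{Lip} for an expansion from which the renormalons have been removed. David, Feldman and Rivasseau \cite{DFR} used it to bound the renormalized series. The effective expansion and the role of the sharp Sobolev constant come from this line of work. What we add is the local limit of Theorem~\ref{typical}, the control of subdivergences up to bounded factors, and the passage to the MS scheme through the fixed point. Theorem~\ref{main} also agrees with the expectation of Berg\`ere and David \cite{BD} that renormalization group functions need not contain renormalons.

The instanton calculation of McKane, Wallace and de Alcantara Bonfim \cite{MWB} predicts $\beta_k\sim C_\beta\,k!\,k^{3+N/2}$, with $C_\beta\approx0.0242$ for $N=1$. Numerical work has compared $\beta_k^{\rm prim}$ directly with this formula. By Theorem~\ref{main}, the prediction for $N=1$ is equivalent to the same formula for $\beta_k^{\rm prim}$ with the constant $\sqrt e\,C_\beta\approx0.040$. Borinsky and Favorito \cite{BF} fitted $0.055\pm0.015$ to their data, and found that imposing $0.0242$ spoils the fit.

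At six and seven loops the primitive graphs give $69\%$ and $78\%$ of the beta function \cite{KP,Mc}. We now know that this proportion passes $100\%$ and tends to about $165\%$. Balduf and Panzer \cite{BP} had already found numerical evidence against primitive dominance in a tropical analogue of the theory, where the proportion appears to settle near one half.

\subsection{Outlook}

For this beta function, the question of \cite{CY} has a mixed answer. Large primitive graphs determine the growth completely, up to a constant factor. Insertions of the one-loop graph determine that factor, and all other insertions are negligible. The Dyson-Schwinger equations of \cite{CY} with finitely many primitives cannot show this behaviour, since they omit the graphs that drive it.

We have not proved the power $k^{3+N/2}$ or the constant $C_\beta$. Theorem~\ref{main} reduces both to a statement about a sum of convergent integrals of positive functions, with no renormalization left in it. We also say nothing about Borel summability, or about $N\le0$, where the weights are not positive. Positivity is likewise the obstacle for gauge theories: Section~\ref{shape} depends on it, and it fails there.

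\end{document}
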